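\documentclass[11pt,a4paper,leqno]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newcommand{\halmos}{\quad\hfill\mbox{$\Box$}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\La}{\Lambda}
\newcommand{\vep}{\varepsilon}
\newcommand{\cF}{{\cal F}}
\newcommand{\cL}{{\cal L}}
\newcommand{\Cont}{\operatorname{Cont}}
\newcommand{\diam}{\operatorname{diam}}

\begin{document}
\title{Local limit theorems for the length\\ of critical percolation interfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the interfaces of critical site percolation on the triangular
lattice. We show that the interface loop through a given edge has exactly $n$
edges, $n$ large and even, with a probability of order $n^{-8/7}$, and that this
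probability is asymptotic to $2/(7n)$ times the probability of having at least
$n$ edges. This proves the hull exponent $15/7$ in the pointwise form predicted
in the physics literature. Moreover, the number of steps of the chordal
exploration path satisfies a local limit theorem, and its limit, the Minkowski
content of SLE$_6$, has an infinitely differentiable density. The proofs rest on
estimates of the Fourier transform, obtained by resampling boxes whose size is
adapted to the frequency.
\end{abstract}

\section{Introduction}

This paper deals with the exact number of steps of an interface in critical
planar percolation. When the faces of the hexagonal lattice are coloured by fair
coin tosses, the edges between faces of different colours form loops, also
called hulls or perimeters. We ask for the probability that such a loop has a
prescribed length.

The expected answer has been known for forty years. Sapoval, Rosso and Gouyet
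1985 proposed the value $7/4$ for the dimension of a hull, and Saleur and
Duplantier 1987 derived it by Coulomb gas methods. Scaling then predicts that
the number per site of hulls with exactly $n$ edges decays like $n^{-15/7}$, see
Ziff 1986 for a numerical test. Equivalently, the kinetic walk of Weinrib and
Trugman 1985, which traces a hull, should close at step $n$ with probability of
order $n^{-8/7}$.

Much of this picture is rigorous. Building on Smirnov 2001, the arm exponents
were computed by Smirnov and Werner 2001, and the scaling limit of the loops was
constructed by Camia and Newman 2006. Garban, Pete and Schramm 2013 proved
convergence of the counting measure on an interface. Holden, Li and Sun 2022
identified the limit with the Minkowski content of Lawler and Rezaei 2015. Du,
Gao, Li and Zhuang 2024 obtained sharp asymptotics for the arm probabilities.

These results describe the length up to an error which is small compared with
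the length itself. They leave three questions open. Does the predicted power law
hold for individual values of $n$? Does convergence in law of the length come
with a local limit theorem? Does the limit law have a smooth density? We are not
aware of an earlier answer to any of them. Theorems \ref{theo:chordal} and
\ref{theo:loop} answer all three affirmatively.

The length is not monotone in the colours, and a single hexagon can change it by
a macroscopic amount. We therefore look for small boxes whose resampling leaves
the large scale connections intact. Given everything else, these boxes
contribute independent terms to the length. Conditioning on the complement of
separated blocks is a classical route to local limit theorems, see Dobrushin and
Tirozzi 1977 or Penrose and Peres 2011. Here the blocks are needed at all
scales. We choose their size as a function of the frequency, as Fournier and
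Printems 2010 and De Marco 2011 do with a time window in their work on densities
of diffusions.

The main point is that resampling a box changes the length by the right order of
magnitude, for most configurations outside the box (Proposition
\ref{prop:fluct}). We move the interface from one side of a point to the other
by recolouring tiny squares one after the other. Six arms are too rare to
appear during this procedure. Hence at some step the interface gains or loses
exactly one long excursion, and nothing can compensate for it.

Section \ref{sec:main} introduces the model and states the results, and Section
\ref{sec:disc} comments on their scope. Section \ref{sec:fourier} contains the
Fourier estimate, Theorem \ref{theo:fourier}, and the proof of Theorem
\ref{theo:chordal}. Theorem \ref{theo:loop} is proved in Section
\ref{sec:loop}. The proofs of four auxiliary lemmas are collected in the
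appendix.

\section{Percolation interfaces and their length. Main results.}\label{sec:main}

\subsection{Loops and exploration paths}

Take the hexagonal lattice with edges of length one and a hexagon centred at the
origin. Colour the hexagons black or white, independently and with equal
probabilities. The edges separating the two colours form disjoint simple cycles,
almost surely finite, which we call {\it loops}. An {\it arc} is a path of
consecutive edges of a loop, and $|\cdot|$ denotes the number of edges. The
lattice being bipartite, loops have even length.

Put $\La_s(z)=z+[-s,s]^2$ and $\La_s=\La_s(0)$. A hexagon is said to lie in a
set if its centre does. Fix an edge $e_0$ of the central hexagon. Let $\ell$ be
the loop through $e_0$, with $\ell=\emptyset$ if there is none, and write
$$ \alpha(s)=P(\ell \mbox{ leaves } \La_s) $$
for the two-arm probability.

Let $\Omega$ be a bounded Jordan domain with $C^\infty$ boundary and two
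distinct boundary points $\zeta_1,\zeta_2$. For large $L$ we approximate
$L\Omega$ in the usual way by a simply connected union of hexagons, called
{\it free}, whose boundary is within bounded distance of $\partial(L\Omega)$.
Free hexagons keep their random colours. The surrounding {\it boundary hexagons}
are made black along one of the two boundary arcs between $L\zeta_1$ and
$L\zeta_2$, and white along the other. The interface joining the two marked
points is the {\it exploration path} $\gamma_L$. Its end points are
deterministic, and so is the parity of $|\gamma_L|$.

\subsection{Known facts}

A {\it crossing} of $\La_R(z)\setminus\La_r(z)$ is an arc with one end vertex in
$\La_r(z)$, the other outside $\La_R(z)$, and all remaining vertices in the
annulus. Every loop contains an even number of crossings. For compact
$F\subset\R^2$ put
$$ \Cont(F)=\limsup_{\rho\to0}\rho^{-1/4}\,
   {\rm Area}\{x:{\rm dist}(x,F)\le\rho\}. $$
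We shall use the following published results.

\medskip\noindent
{\bf (P1)} (See Nolin 2008.) Increasing events are positively correlated (FKG).
A large rectangle of given shape is crossed by a black path, and a large annulus
of given shape contains a black circuit, with probability bounded away from $0$
and $1$ (RSW). The number of crossings of an annulus of given shape has
exponential tails, uniformly in its size.

\medskip\noindent
{\bf (P2)} (Smirnov and Werner 2001, Nolin 2008.) The four-arm and six-arm
exponents are $5/4$ and $35/12$. By quasi-multiplicativity, for $1\le r<R$ the
annulus $\La_R(z)\setminus\La_r(z)$ has at least four crossings with probability
at most $C(r/R)^{6/5}$, and at least six with probability at most
$C(r/R)^{5/2}$. The three-arm exponent in a half-plane is $2$. In particular,
two disjoint arcs cross a half-annulus of radii $\delta s$ and $s$ with a
probability whose upper limit as $s\to\infty$ is at most $C\delta^{3/2}$, for
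any fixed orientation.

\medskip\noindent
{\bf (P3)} (Holden, Li and Sun 2022.) There is a function
$a(L)\asymp L^2\alpha(L)$, the same for all $\Omega$, with the following
property. If each edge is run through in time $1/a(L)$, then $L^{-1}\gamma_L$
converges in law, uniformly and jointly with its duration, to chordal SLE$_6$ in
its natural parametrization. This is a continuous curve $\gamma$ on $[0,T]$,
$0<T<\infty$, such that $\Cont(\gamma[s,t])=t-s$ for all $s\le t$.

\medskip\noindent
{\bf (P4)} (Camia and Newman 2006.) The collection of all loops, scaled by
$L^{-1}$, converges in law. Loops are compared in the uniform distance up to
reparametrization, and collections of loops in the induced Hausdorff distance,
on the compactified plane.

\medskip
Applying {\bf (P3)} to $\Omega$ and $\lambda\Omega$ gives
$a(\lambda L)/a(L)\to\lambda^{7/4}$. Thus $a$ is regularly varying, and we may
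take it continuous and strictly increasing on $[1,\infty)$. Potter's bounds
give, for $1\le s\le L$,
\begin{equation}\label{eq:potter}
c\Big(\frac sL\Big)^{9/5}\le\frac{a(s)}{a(L)}\le C\Big(\frac sL\Big)^{5/3},
\qquad
c\Big(\frac Ls\Big)^{1/5}\le\frac{\alpha(s)}{\alpha(L)}
\le C\Big(\frac Ls\Big)^{1/3}.
\end{equation}

\subsection{The length of the exploration path}

\begin{theo}\label{theo:chordal}
The Minkowski content $T$ of SLE$_6$ in $(\Omega,\zeta_1,\zeta_2)$ satisfies
\begin{equation}\label{eq:decay}
|E\,e^{i\xi T}|\le C\exp(-c|\xi|^{4/7}),\qquad \xi\in\R .
\end{equation}
In particular $T$ has a density $p\in C^\infty(\R)$. Moreover,
$$ \lim_{L\to\infty}\ \sup_n\ \Big|\frac{a(L)}2\,P(|\gamma_L|=n)
   -p\Big(\frac n{a(L)}\Big)\Big|=0, $$
where $n$ runs over the integers having the parity of $|\gamma_L|$.
\end{theo}

\begin{cor}\label{cor:gevrey}
We have $\|p^{(k)}\|_\infty\le C^{k+1}k^{7k/4}$ for $k\ge1$, and
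$p(x)\le C\exp(-cx^{-4/3})$ for $x>0$.
\end{cor}

\subsection{The length of a loop}

Write $a^{-1}$ for the inverse function of $a$. It is regularly varying of index
$4/7$.

\begin{theo}\label{theo:loop}
There is a constant $\kappa\in(0,\infty)$ such that, as $n\to\infty$ through
even integers,
$$ P(|\ell|=n)\ \sim\ \frac2{7n}\,P(|\ell|\ge n)\ \sim\
   \frac{2\kappa}{7\,(a^{-1}(n))^2}. $$
In particular $P(|\ell|=n)=n^{-8/7+o(1)}$.
\end{theo}

By Du, Gao, Li and Zhuang 2024 we have $\alpha(L)\asymp L^{-1/4}$, hence
$a^{-1}(n)\asymp n^{4/7}$. The mean number per hexagon of loops of length $n$
equals $3P(|\ell|=n)/n$. We obtain:

\begin{cor}
For large even $n$, $P(|\ell|=n)\asymp n^{-8/7}$, and the mean number per
hexagon of loops with exactly $n$ edges is of order $n^{-15/7}$.
\end{cor}

\section{Discussing the scope of the results}\label{sec:disc}

The Fourier estimate alone gives upper bounds and regularity in $n$. The lower
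bound in Theorem \ref{theo:loop} comes from scale invariance, which forces the
limiting intensity of loop lengths to be a pure power. A bounded domain has no
such invariance, and we do not prove that $p$ is positive at every point of
$(0,\infty)$. We do not compute $\kappa$ either. Finally, the smoothness of $p$
is obtained through the lattice model, so our argument says nothing about SLE
with parameter different from $6$.

\section{Decay of the Fourier transform of the length: proof of Theorem
\ref{theo:chordal}}\label{sec:fourier}

\subsection{Notation and auxiliary estimates}

Constants $c,C$ may change from line to line and may depend on
$(\Omega,\zeta_1,\zeta_2)$. Distances and diameters are Euclidean. The four
lemmas of this subsection are proved in the appendix.

The {\it tiles} of size $S$ are the squares $\La_{S/2}(Sx)$, $x\in\Z^2$. Tiles
are called {\it congruent} if their indices agree modulo $9$.

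\begin{lem}\label{lem:tiles}
There is $\vep_0>0$ with the following property. Suppose that each tile is good
or bad, that it is bad with probability at most $\vep_0$, and that the states of
congruent tiles are independent. Let $U$ be a union of $n_0$ tiles and put
$m=\lfloor D/(2S)\rfloor$. With probability at least $1-n_0e^{-m}$, every curve
in $U$ of diameter at least $D$ meets at least $m/162$ congruent good tiles.
\end{lem}

Let $N(z,s)$ be the number of edges in $\La_{2s}(z)$ which belong to loops of
diameter at least $s/2$. Let $A_s$ be the event that $\ell$ leaves $\La_s$ but
not $\La_{2s}$.

\begin{lem}\label{lem:moments}
For $s\ge4$, $k\ge1$ and all $z$,
$$ E\,N(z,s)^k\le C_k\,a(s)^k,\qquad
   E(|\ell|^k;A_s)\le C_k\,\alpha(s)\,a(s)^k . $$
\end{lem}

The next lemma allows us to transfer {\bf (P3)} to arbitrary arcs. Write
$\mathbb D$ for the unit disc.

\begin{lem}\label{lem:cover}
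For every $\vep>0$ there are finitely many pairs of marked points on
$\partial\mathbb D$ such that, for large $s$, the following holds with
probability at least $1-\vep$. Every arc in $\frac s2\mathbb D$ whose loop
leaves $s\mathbb D$ is part of the exploration path in $s\mathbb D$ associated
with one of these pairs.
\end{lem}

\begin{lem}\label{lem:short}
There are $v_0,S_0>0$ such that for $v\le v_0$, $vr\ge S_0$, $K\ge1$ and all
$z$, the probability that $\La_{Kr}(z)$ contains an arc of diameter at least
$r/3$ with fewer than $v\,a(r)$ edges is at most $CK^2v^{-2}e^{-c/v}$.
\end{lem}

Given constants $\tau,r_0>0$, we attach to a frequency $t\in(0,\pi/2]$ the scale
\begin{equation}\label{eq:scale}
r(t)=\inf\{r\ge r_0:\ t\,a(r)\ge\tau\}.
\end{equation}
The main estimate of this section reads as follows.

\begin{theo}\label{theo:fourier}
There are $\tau,r_0,c,C>0$ such that for all large $L$ and all $0<t\le\pi/2$,
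$$ \big|E\,e^{it|\gamma_L|}\big|\le Ce^{-cL/r(t)},\qquad
   \big|E\big(e^{it|\ell|};A_L\big)\big|\le C\alpha(L)\,e^{-cL/r(t)} . $$
\end{theo}

\subsection{Strands}

Let $r\ge10$, $K\ge10$ and $R=Kr$. The {\it cell} of a point $z$ is
$\La_{R+2}(z)$, and $B_z$ is the set of hexagons in $\La_{3r}(z)$. Let $\cF_z$
be generated by the colours of all hexagons outside $B_z$.

We call $z$ {\it simple} if $\La_R(z)\setminus\La_{4r}(z)$ has exactly two
crossings. No crossing borders on $B_z$, so this event and the two crossings are
$\cF_z$-measurable. Both crossings then belong to one loop $\cL_z$. If we cut
$\cL_z$ at its vertices outside $\La_R(z)$, exactly one piece has a vertex in
$\La_{4r}(z)$. It starts with one crossing and ends with the other. We call it
the {\it strand} $\sigma_z$, and we put
$$ \varphi_z(t)=E\big(e^{it|\sigma_z|}\mid\cF_z\big). $$
This is a function of the colours in the cell outside $B_z$. Annuli with a
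minimal number of crossings serve a similar decoupling purpose in Garban, Pete
and Schramm 2013.

\begin{lem}\label{lem:strand}
Let $z$ be simple. Let $\Gamma$ be either a loop through a given edge outside
the cell, or an exploration path for which all hexagons of the cell are free. If
$\Gamma$ has a vertex in $\La_{4r}(z)$, then this vertex lies on $\sigma_z$ and
$\sigma_z\subset\Gamma$. In this case a recolouring of $B_z$ changes $\Gamma$
only by substituting the new strand for the old one. Otherwise it does not
change $\Gamma$.
\end{lem}

{\bf Proof.} Cut $\Gamma$ at its vertices outside $\La_R(z)$. A piece with a
vertex in $\La_{4r}(z)$ starts and ends with a crossing, hence equals
$\sigma_z$. The other pieces do not border on $B_z$. The new strand has the same
first and last edges as the old one. \halmos

\subsection{Fluctuations of the length of a strand}

\begin{prop}\label{prop:fluct}
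Let $K\ge10$ and $\vep\in(0,1)$. There are $\delta,\tau>0$ and $r_0\ge10$ such
that, for all $0<t\le\pi/2$ and all $z$, with $r=r(t)$ as in (\ref{eq:scale}),
\begin{equation}\label{eq:rigid}
P\big(z\mbox{ is simple},\ \sigma_z\mbox{ has a vertex in }\La_{r/2}(z),\
|\varphi_z(t)|>1-\delta\big)\le\vep .
\end{equation}
\end{prop}

{\bf Proof.} We drop $z$ from the notation, so that squares are centred at $z$
unless another centre is shown. We work on the event that $z$ is simple. Let $h$
be the conditional probability, given $\cF$, that $\sigma$ has a vertex in
$\La_{r/2}$. The part of the event in (\ref{eq:rigid}) on which $h<\vep/2$ has
probability at most $\vep/2$.

By (\ref{eq:scale}), either $t\,a(r)=\tau$, or $r=r_0$ and $t>\tau/a(r_0)$.
Steps 1 to 3 treat the first case and determine $\tau$ and $r_0$. Step 4 treats
the second.

\medskip
{\it Step 1: the loop can pass on either side of $z$.} Let $e$ be one of the two
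end edges of $\sigma$, chosen in an $\cF$-measurable way, and let $x_b,x_w$ be
its black and white hexagons. The {\it black side} of $\cL$ is the component of
its complement which contains the interior of $x_b$. The other component is the
white side.

Let $Q$ be the set of hexagons in $\La_r$. Let $G_b$ be the event that
\begin{itemize}
\item a black path avoiding $Q$ joins $x_b$ to $\La_{3r/2}$, and
\item a black circuit in $\La_{3r}\setminus\La_{2r}$ surrounds $z$.
\end{itemize}
Given $\cF$, both conditions are increasing in the colours of $B\setminus Q$ and
do not involve $Q$. The first holds whenever $\sigma$ reaches $\La_{r/2}$: follow
the black hexagons along $\sigma$. Hence $P(G_b\mid\cF)\ge ch$ by {\bf (P1)}.

On $G_b$ the path meets the circuit. No loop crosses a monochromatic path, so
the circuit lies on the black side of $\cL$. Since $\cL$ passes through $e$, it
stays outside the circuit. Thus $z$ lies on the black side. The event $G_w$
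defined with the colours exchanged also satisfies $P(G_w\mid\cF)\ge ch$, and it
puts $z$ on the white side.

Let $\omega$ be the colouring, and let $\omega'$ be obtained from it by
resampling $B\setminus Q$ independently. Let $G$ be the event that
$\omega\in G_b$, that $\omega'\in G_w$, and that $Q$ contains a black circuit
surrounding $\La_{r/2}$. These three events are independent given $\cF$, so
\begin{equation}\label{eq:G}
P(G\mid\cF)\ge c_0h^2
\end{equation}
with an absolute constant $c_0>0$.

\medskip
{\it Step 2: at some intermediate step the length jumps.} Let $w>0$ be small and
put $v=w^{1/10}$. Assume $wr\ge\max(10,S_0)$. Split $B\setminus Q$ into
$J\le Cw^{-2}$ groups, the $j$-th of which lies in a square $\La_{wr}(y_j)$ with
$y_j\in\La_{3r}$. Let $\omega^j$ agree with $\omega'$ on the first $j$ groups
and with $\omega$ elsewhere. Given $\cF$, each $\omega^j$ has the same law as
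$\omega$. Write $\cL^j$ and $\sigma^j$ for its loop and strand.

Let $H$ be the event that, for some $j$, one of the following occurs.
\begin{itemize}
\item[(a)] In $\omega^j$, the annulus $\La_{vr}(y_j)\setminus\La_{2wr}(y_j)$ has
six or more crossings.
\item[(b)] In $\omega^j$, some arc in $\La_R$ of diameter at least $r/3$ has
fewer than $v\,a(r)$ edges.
\item[(c)] In $\omega^{j-1}$ or in $\omega^j$, $N(y_j,vr)>v\,a(r)/2$.
\item[(d)] In $\omega^j$, $N(z,R)>a(r)/\tau$.
\end{itemize}
In (b) and (d) we include $j=0$. We claim that on $G\setminus H$ there is $j$
such that
\begin{equation}\label{eq:jump}
\tfrac12\,v\,a(r)\ \le\ \big||\sigma^j|-|\sigma^{j-1}|\big|\ \le\ a(r)/\tau .
\end{equation}
The upper bound holds for every $j$, because $|\sigma|\le N(z,R)$.

For the lower bound, note that the circuit in $Q$ is present in all $\omega^j$
and keeps every $\cL^j$ away from $\La_{r/2}$. By Step 1 there is $j$ such that
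$z$ lies on the black side of $\cL^{j-1}$ and on the white side of $\cL^j$. The
symmetric difference of these two loops is a disjoint union of cycles contained
in $\La_R$. A path from $z$ to $x_b$ crosses it an odd number of times, so one
of the cycles separates $z$ from $x_b$. As $x_b$ has a vertex outside $\La_R$,
this cycle surrounds $z$. It therefore surrounds $\La_{r/2}$, and it contains a
point at distance at least $r/2$ from $y_j$.

Put $V=\La_{2wr}(y_j)$. An {\it excursion} is an arc of at least two edges whose
end vertices are in $V$ and whose other vertices are not. Edges with a vertex
outside $V$ do not border on the $j$-th group, so $\omega^{j-1}$ and $\omega^j$
have the same excursions. Call an excursion {\it long} if it leaves
$\La_{vr}(y_j)$. A long excursion contains two crossings of the annulus in (a),
so there are at most two long excursions.

The loops $\cL^{j-1}$ and $\cL^j$ are different and both contain $e$. Hence both
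visit $V$, and both contain the long excursion $\eta_0$ through $e$. The point
found above lies on a second long excursion $\eta_1$, which belongs to exactly
one of the two loops. This excursion is contained in $\La_R$ and has diameter at
least $r/3$. As (b) fails, the loop containing it has at least
$|\eta_0|+v\,a(r)$ edges. The other loop consists of $\eta_0$ and of edges in
$\La_{vr}(y_j)$. As (c) fails, it has at most $|\eta_0|+v\,a(r)/2$ edges. By
Lemma \ref{lem:strand} the two loops differ only in their strands, and
(\ref{eq:jump}) follows.

\medskip
{\it Step 3: choice of the constants.} We bound (a) by {\bf (P2)} and (b) by
Lemma \ref{lem:short}. For (c) and (d) we use Markov's inequality,
(\ref{eq:potter}), and Lemma \ref{lem:moments} with $k=45$ and $k=1$
respectively. This gives
$$ P(H)\le Cw^{-2}\big(w^{9/4}+K^2v^{-2}e^{-c/v}+w^3+K^2\tau\big). $$
Choose first $w$ and then $\tau$ such that $P(H)\le c_0\vep^3/16$, and put
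$r_0=\max(10,S_0)/w$. Then $P(H\mid\cF)\le c_0\vep^2/8$ outside an event of
probability at most $\vep/2$.

Put $X_j=\exp(it|\sigma^j|)$. Since $t\,a(r)=\tau$, (\ref{eq:jump}) implies
$|X_j-X_{j-1}|\ge v\tau/4$. Also
$E(|X_j-\varphi(t)|^2\mid\cF)=1-|\varphi(t)|^2$ for every $j$. Together with
(\ref{eq:G}) we get
$$ 4J\big(1-|\varphi(t)|^2\big)\ \ge\
   \sum_{j=1}^JE\big(|X_j-X_{j-1}|^2\mid\cF\big)\ \ge\
   \Big(\frac{v\tau}4\Big)^2\big(c_0h^2-P(H\mid\cF)\big). $$
If $h\ge\vep/2$ and $P(H\mid\cF)\le c_0\vep^2/8$, the last bracket is at least
$c_0\vep^2/8$. This proves (\ref{eq:rigid}) in the first case.

\medskip
{\it Step 4: frequencies of order one.} Now $r=r_0$ and
$\tau/a(r_0)<t\le\pi/2$. Suppose that $\sigma$ has a vertex $o$ in $\La_{r/2}$.
The three hexagons at $o$ form a graph $W$, consisting of a cycle of $12$ edges
and three spokes from $o$ to every fourth vertex of the cycle. Let $x$ and $y$
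be the first and last vertices of $\sigma$ in $W$. They are distinct and have
neighbours outside $W$, so neither lies on a spoke. One of the two paths from
$x$ to $y$ along the cycle thus passes through the ends of two spokes. Replacing
the four edges between these ends by the two spokes gives a second
self-avoiding path from $x$ to $y$, shorter by exactly $2$.

Substitute either path for the part of $\sigma$ between $x$ and $y$. This turns
$\cL$ into a simple cycle. Colour each hexagon bordering on the new path
according to the side of this cycle on which it lies, in agreement with the
colours along the retained part. There is no conflict, since a hexagon lies on
one side of a simple cycle only. Only hexagons of $B$ are recoloured.

Given $\cF$, the length $|\sigma|$ therefore takes two values differing by $2$,
each with probability at least $2^{-\#B}$. Hence
$$ 1-|\varphi(t)|^2\ge 4^{-\#B}(1-\cos2t). $$
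The right side is bounded below on our range of $t$. After decreasing $\delta$,
the event in (\ref{eq:rigid}) is empty. \halmos

\subsection{Proof of Theorem \ref{theo:fourier}}

We treat $\Gamma=\gamma_L$ and $\Gamma=\ell$ together. Put $r=r(t)$, $R=Kr$ and
$S=MR$, with constants $M,K\ge10$ to be chosen. We may assume $S\le c_1L$ for a
small constant $c_1$, since otherwise the assertion is trivial.

A point $z\in r\Z^2$ is {\it admissible} if its cell consists of free hexagons
(for $\gamma_L$), or is contained in $\La_L\setminus\La_{L/3}$ (for $\ell$). It
is {\it active} if it is admissible and simple, $\sigma_z\subset\Gamma$, and
$|\varphi_z(t)|\le1-\delta$.

\medskip
{\it Step 1: there are many active points.} With $d=|\zeta_1-\zeta_2|$, the path
$\gamma_L$ crosses the annulus of radii $dL/4$ and $dL/2$ around $L\zeta_1$. On
$A_L$, the loop $\ell$ crosses $\La_{3L/4}\setminus\La_{L/2}$. We consider the
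tiles of size $S$ meeting the relevant annulus. Such a tile, with index $x$, is
called good if the random colouring of the plane satisfies the following
conditions.
\begin{itemize}
\item[(i)] Fewer than $K$ points $z\in r\Z^2\cap\La_{3S}(Sx)$ have four or more
crossings of $\La_R(z)\setminus\La_{4r}(z)$.
\item[(ii)] The event in (\ref{eq:rigid}) occurs for no
$z\in r\Z^2\cap\La_{3S}(Sx)$.
\item[(iii)] (Only for $\gamma_L$.) No monochromatic path in $\La_{3S}(Sx)$ of
diameter at least $S$ stays within distance $8R$ of $\partial(L\Omega)$.
\end{itemize}
These conditions involve only hexagons in $\La_{4S}(Sx)$, so congruent tiles are
independent.

If $c_1$ is small, depending on $M$ and the marked domain, then $\La_{4S}(Sx)$
contains boundary hexagons of at most one colour, and the part of
$\partial(L\Omega)$ in this square is within distance $R$ of a line. A path as
in (iii) is then confined to a strip of width $18R$. By RSW, (iii) fails with
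probability at most $Ce^{-cM}$. By {\bf (P2)} and Markov's inequality, (i) fails
with probability at most $CM^2K^{-1/5}$. By Proposition \ref{prop:fluct}, (ii)
fails with probability at most $CM^2K^2\vep$. We choose $M$, then $K$, then
$\vep$, such that the sum of these bounds is at most $\vep_0$. This fixes
$\delta,\tau$ and $r_0$.

Suppose that $\Gamma$ meets a good tile. It then crosses
$\La_{2S}(Sx)\setminus\La_{S/2}(Sx)$. In the case of $\gamma_L$, the hexagons
along one side of this piece are all free. So by (iii) the piece has a vertex at
distance at least $7R$ from $\partial(L\Omega)$. In the case of $\ell$ take any
vertex of the piece.

Follow $\Gamma$ from this vertex until it leaves the square of half-side $2R$
around it. On the way it has vertices in $\La_{r/2}(z)$ for at least $K$
distinct points $z\in r\Z^2\cap\La_{3S}(Sx)$, all admissible. The annulus of
each of these points has a positive even number of crossings. By (i), one of the
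points is simple. By Lemma \ref{lem:strand} and (ii), it is active.

Active points obtained from distinct congruent tiles are at distance at least
$3S>8R$ from each other. Lemma \ref{lem:tiles} now provides an event $H_L$,
depending only on the states of our tiles, such that $P(H_L)\le Ce^{-cL/r}$.
Outside $H_L$ (and on $A_L$ in the case of $\ell$), there are at least $cL/r$
active points at mutual distances larger than $8R$.

\medskip
{\it Step 2: resampling.} Independently of the colouring, mark each admissible
point with probability $1/2$. A point is {\it selected} if it is marked and no
other point within distance $4R$ is marked. Selected points have disjoint cells.
Each admissible point is selected with probability at least $c_K>0$, and these
events are independent for points at mutual distances larger than $8R$.

Let ${\cal G}$ be generated by the marks, by the colours outside the boxes $B_z$
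of the selected points, and by the colours in $B_z$ for those selected $z$ which
are not simple. Given ${\cal G}$, the remaining boxes carry independent uniform
colourings. Apply Lemma \ref{lem:strand} to one box at a time. It shows that the
set $I$ of selected simple points with $\sigma_z\subset\Gamma$ is
${\cal G}$-measurable, and so is $|\Gamma|-\sum_{z\in I}|\sigma_z|$. In the case
of $\ell$, the event $A_L$ is ${\cal G}$-measurable too, since the cells lie in
$\La_L$. Consequently
$$ \big|E(e^{it|\Gamma|}\mid{\cal G})\big|=\prod_{z\in I}|\varphi_z(t)|
   \le(1-\delta)^{Y}, $$
where $Y$ is the number of selected active points.

Being active depends on the colouring only. Given a colouring with $cL/r$
separated active points, the mean of $(1-\delta)^Y$ over the marks is at most
$(1-c_K\delta)^{cL/r}$. With Step 1 this proves the bound for $\gamma_L$. For
$\ell$ it gives
$$ \big|E(e^{it|\ell|};A_L)\big|\le P(A_L\cap H_L)+\alpha(L)e^{-cL/r}. $$
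Here $H_L$ depends only on hexagons outside $\La_{L/3}$. It is therefore
independent of the event that $\ell$ leaves $\La_{L/4}$, and
$P(A_L\cap H_L)\le\alpha(L/4)P(H_L)\le C\alpha(L)e^{-cL/r}$. \halmos

\subsection{Theorem \ref{theo:fourier} implies Theorem \ref{theo:chordal}}

By (\ref{eq:scale}), $t\,a(r(t))$ is bounded. So (\ref{eq:potter}) yields
$t\,a(L)\le C(1+L/r(t))^2$, and
\begin{equation}\label{eq:dom}
e^{-cL/r(t)}\le C\exp\big(-c'\sqrt{t\,a(L)}\,\big),\qquad0<t\le\pi/2 .
\end{equation}
Put $\psi_L(\xi)=E\exp(i\xi|\gamma_L|/a(L))$. By {\bf (P3)},
$\psi_L(\xi)\to E\,e^{i\xi T}$. For fixed $\xi>0$ and large $L$, the scale
$r=r(\xi/a(L))$ satisfies $a(L)/a(r)=\xi/\tau$. By regular variation,
$L/r\to(\xi/\tau)^{4/7}$. Thus Theorem \ref{theo:fourier} gives
(\ref{eq:decay}), and $T$ has a smooth density.

For $n$ having the parity of $|\gamma_L|$, Fourier inversion reads
$$ \frac{a(L)}2P(|\gamma_L|=n)=\frac1{2\pi}\int_{|\xi|\le\pi a(L)/2}
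   e^{-i\xi n/a(L)}\psi_L(\xi)\,d\xi . $$
By (\ref{eq:dom}), $|\psi_L(\xi)|\le C\exp(-c|\xi|^{1/2})$ on the domain of
integration. Hence $\psi_L$, extended by zero outside this domain, converges in
$L^1(\R)$ to the characteristic function of $T$. This gives the local limit
theorem, uniformly in $n$.

As for Corollary \ref{cor:gevrey}, integrating $|\xi|^k$ against
(\ref{eq:decay}) bounds $p^{(k)}$. Since $p$ vanishes on $(-\infty,0]$, Taylor's
formula gives $p(x)\le C(C_1xk^{3/4})^k$ for all $k\ge1$. For small $x$ take
$k=\lfloor(eC_1x)^{-4/3}\rfloor$. \halmos

\section{Proof of Theorem \ref{theo:loop}.}\label{sec:loop}

Put $b(L)=a(L)/L^2\asymp\alpha(L)$ and $u_s(n)=P(|\ell|=n,\,A_s)$. Fourier
inversion, Theorem \ref{theo:fourier} and (\ref{eq:dom}) give, for $s\ge4$ and
even $n$,
\begin{equation}\label{eq:grad}
u_s(n)\le C\frac{\alpha(s)}{a(s)},\qquad
|u_s(n+2)-u_s(n)|\le C\frac{\alpha(s)}{a(s)^2}.
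\end{equation}
(For bounded $s$ these bounds are trivial.) By Lemma \ref{lem:moments},
\begin{equation}\label{eq:tail}
P(|\ell|\ge n,\,A_s)\le C\alpha(s)\big(a(s)/n\big)^4 .
\end{equation}
Unless stated otherwise, sums over $s$ run over $s=4,8,16,\ldots$. Loops
contained in $\La_4$ have bounded length and play no role. We first identify the
tail of $|\ell|$ and then pass to individual values.

\medskip
{\it Step 1: macroscopic loops converge jointly with their lengths.} Fix
$\rho>0$ and a bounded region. Consider the loops $\lambda$ such that
$L^{-1}\lambda$ lies in this region and has diameter larger than $3\rho$. By
{\bf (P1)}, their number is bounded in $L^2$.

Two such loops do not merge in the limit. Indeed, suppose that after scaling
they are $\delta$-close. Follow both towards one of finitely many fixed
horizontal or vertical lines, starting at distance at least $\rho/2$ from it,
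until one of them reaches it. This produces two disjoint arcs crossing one of
$O(1/\delta)$ half-annuli of radii $O(\delta)$ and $\rho/4$. By {\bf (P2)}, this
has probability $O(\delta^{1/2})$ as $L\to\infty$. So the convergence in
{\bf (P4)} matches macroscopic loops one to one.

Fix a Borel rule which cuts a continuous loop $\lambda$ into finitely many
consecutive pieces $\lambda^1,\ldots,\lambda^k$ of diameter less than $\rho/8$,
and put $m(\lambda)=\sum_i\Cont(\lambda^i)$. We claim that the rescaled loops,
marked with $|\lambda|/a(L)$, converge in law to the limit loops marked with
$m$.

Take the finitely many discs of radius $\rho$ centred at the points of
$\frac\rho8\Z^2$ near our region. After dilation by $L$, move each centre to the
nearest centre of a hexagon. Consider in these discs the exploration paths
provided by Lemma \ref{lem:cover} for $\vep=1/2,1/3,\ldots$. From any sequence
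of values of $L$ we can extract a subsequence, and couple the colourings, so
that the loops and all these parametrized paths converge almost surely.

Let $L^{-1}\lambda_L\to\lambda$, and cut $\lambda_L$ into arcs $\lambda_L^i$
with $L^{-1}\lambda_L^i\to\lambda^i$. For large $L$, each $\lambda_L^i$ lies
within half the radius of the centre of one of our discs, and $\lambda_L$ leaves
that disc. Fix $\vep$, and let $C_L$ be the event that the conclusion of Lemma
\ref{lem:cover} holds in all the discs. Then $P(C_L)\ge1-C\vep$.

On $C_L$, the arc $\lambda_L^i$ is the restriction of one of finitely many
exploration paths to a time interval of length $|\lambda_L^i|/a(L)$. Any
sequence of values of $L$ for which $C_L$ occurs has a subsequence along which
this path is the same and the interval converges, say to $[s,t]$. By {\bf (P3)},
$\Cont(\lambda^i)=t-s$. Hence $|\lambda_L|/a(L)\to m(\lambda)$ along the values
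of $L$ for which $C_L$ occurs. As $\vep$ is arbitrary, the lengths converge in
probability. The function $m$ does not depend on the subsequence, and the claim
follows.

\medskip
{\it Step 2: the tail.} Let $F\ge0$ be continuous with compact support in
$(0,\infty)^2$. Let $\chi\ge0$ be continuous on $\R^2$, with compact support and
integral one. Write $z(\lambda)$ for the centre of the smallest axis-parallel
rectangle containing $\lambda$. Group the possible loops into classes of lattice
translates. The sum of $\chi(z(\lambda)/L)$ over a class is a Riemann sum,
uniformly in the class. As all edges are equivalent under lattice symmetries, we
obtain
$$ E\sum_\lambda\chi\Big(\frac{z(\lambda)}L\Big)\frac{|\lambda|}{a(L)}
   F\Big(\frac{|\lambda|}{a(L)},\frac{\diam\lambda}L\Big)
   =\frac{c_*+o(1)}{b(L)}\,
   E\,F\Big(\frac{|\ell|}{a(L)},\frac{\diam\ell}L\Big), $$
where $c_*$ is the number of edges per unit area. By Step 1, the left side
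converges as $L\to\infty$.

The cutoff on the diameter can be removed. Indeed, (\ref{eq:potter}) and
(\ref{eq:tail}) give, for $x>0$ and $\eta\in(0,1)$,
$$ \sum_{s\le\eta L}P(|\ell|\ge x\,a(L),\,A_s)\le Cx^{-4}\eta\,b(L),\qquad
   \alpha(L/\eta)\le C\eta^{1/5}b(L). $$
Hence the measures $\nu_L=b(L)^{-1}P(|\ell|/a(L)\in\cdot\,)$ converge vaguely on
$(0,\infty)$ to a measure $\nu$. No mass escapes to infinity, since the same
bounds give $\nu_L[x,\infty)\le C\eta^{1/5}+C_\eta x^{-4}$ for large $L$.

Comparing $\nu_L$ with $\nu_{\theta L}$ and using regular variation, we find
$\nu[x,\infty)=\theta^{1/4}\nu[\theta^{7/4}x,\infty)$ for all $\theta,x>0$. Thus
$\nu[x,\infty)=\kappa x^{-1/7}$ with $\kappa<\infty$, and
\begin{equation}\label{eq:regvar}
b(L)^{-1}P(|\ell|\ge x\,a(L))\longrightarrow\kappa x^{-1/7},\qquad x>0 .
\end{equation}
To see that $\kappa>0$, sum the first bound in (\ref{eq:grad}) over
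$n<x\,a(L)$ and over $s=L,2L,4L,\ldots$. This shows that $\ell$ leaves $\La_L$
and has fewer than $x\,a(L)$ edges with probability at most $Cx\,\alpha(L)$. For
small $x$ we get $P(|\ell|\ge x\,a(L))\ge\alpha(L)/2$.

\medskip
{\it Step 3: individual values.} Let $n$ be even, and put $L=a^{-1}(n)$ and
$u(n)=P(|\ell|=n)$. A nonnegative sequence with first term $y$ and increments
bounded by $g$ has sum at least $y^2/(2g)$. So (\ref{eq:grad}) and
(\ref{eq:tail}) imply
$$ u_s(m)\le C\alpha(s)\,a(s)/n^2\qquad\mbox{for all even }m\ge n. $$
We use this bound for $s\le\eta L$, and the second bound in (\ref{eq:grad}) for
$s>\eta L$. Summing with the help of (\ref{eq:potter}), we get for all even
$m\in[n,(1+\theta)n)$
$$ |u(m)-u(n)|\le(C\eta+C_\eta\theta)\,b(L)/n . $$
There are $\theta n/2+O(1)$ such values of $m$. By (\ref{eq:regvar}), the sum of
$u(m)$ over them is $\kappa\,(1-(1+\theta)^{-1/7}+o(1))\,b(L)$. Therefore
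$$ \limsup_{n\to\infty}\Big|\frac{n\,u(n)}{b(L)}
   -2\kappa\,\frac{1-(1+\theta)^{-1/7}}\theta\Big|\le C\eta+C_\eta\theta . $$
Letting first $\theta\to0$ and then $\eta\to0$ gives
$u(n)\sim2\kappa\,b(L)/(7n)$. Since $b(L)/n=L^{-2}$ and
$P(|\ell|\ge n)\sim\kappa\,b(L)$, the theorem is proved. \halmos

\section{Appendix: Some estimates on arcs}

{\bf Proof of Lemma \ref{lem:tiles}.} This is a Peierls argument. The curve
meets a chain of $m$ distinct tiles, each touching the next, and there are at
most $n_08^m$ such chains starting in $U$. If at least half of the tiles of a
chain are bad, then it contains at least $m/162$ congruent bad tiles. This has
probability at most $2^m\vep_0^{m/162}$. Otherwise it contains at least $m/162$
congruent good tiles. It suffices to take $16\,\vep_0^{1/162}=e^{-1}$. \halmos

\medskip\noindent
{\bf Proof of Lemma \ref{lem:moments}.} Moment bounds of this kind are
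classical, compare Nguyen 1988. Take distinct edges $e_1,\ldots,e_k$ in
$\La_{2s}(z)$, $k\ge2$, identified with their midpoints. Let $d_i$ be the
distance from $e_i$ to the nearest of the others.

If all these edges are counted in $N(z,s)$, then the loop through $e_i$ leaves
$\La_{d_i/50}(e_i)$ for every $i$. For the indices with $d_i\ge50$ these events
depend on disjoint sets of hexagons. By (\ref{eq:potter}), the probability that
all $e_i$ are counted is thus at most
$$ C_k\,\alpha(s)^k\prod_{i=1}^k(s/d_i)^{1/3}. $$
Join each index to its nearest neighbour, breaking ties by a fixed ordering of
the pairs. The resulting graph is a forest, and each of its bonds is used at
most twice. So the last product is at most $C_k\prod(s/|e_i-e_j|)^{2/3}$, taken
over the bonds $\{i,j\}$ of the forest.

For every $e'$ we have $\sum_{e\ne e'}(s/|e-e'|)^{2/3}\le Cs^2$. Keeping $e_1$
fixed and summing from the leaves inwards, for each of the finitely many
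forests, gives the bound $C_k\alpha(s)a(s)^{k-1}$. For $k=1$ this bound is
immediate, and tuples with repetitions reduce to smaller $k$. Hence
$$ E\big(N(z,s)^{k-1};\ e_1\mbox{ is counted}\big)\le C_k\,\alpha(s)\,a(s)^{k-1}. $$
Summing over $e_1$ proves the first assertion. On $A_s$ the edge $e_0$ is
counted in $N(0,s)$ and $|\ell|\le N(0,s)$, which proves the second. \halmos

\medskip\noindent
{\bf Proof of Lemma \ref{lem:cover}.} Extend the arc in both directions as long
as both hexagons along each edge are free for $s\mathbb D$. Since the loop
leaves the disc, the extension ends at two vertices $x$ and $y$. At each of them
the third hexagon is a boundary hexagon.

Suppose that $|x-y|\le\delta s$. The disc being convex, two disjoint arcs then
cross one of $O(1/\delta)$ fixed half-annuli of radii $4\delta s$ and $s/4$,
centred on the circle of radius $(1+\delta)s$. By {\bf (P2)}, for large $s$ this
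has probability at most $C\delta^{1/2}$. We choose $\delta$ such that this is
less than $\vep$.

If $|x-y|>\delta s$, we can take two marked points from a fixed $\delta/10$-net
of $\partial\mathbb D$ such that the boundary hexagon at $x$ is black and the
one at $y$ is white. The black hexagons along the extended arc are then joined
to the black boundary by a black path, and the white ones to the white boundary
by a white path. They lie on opposite sides of the exploration path. Hence every
edge of the arc belongs to the exploration path. \halmos

\medskip\noindent
{\bf Proof of Lemma \ref{lem:short}.} Use tiles of size $S=vr$. To each tile
attach the discs of radii $2S$ and $4S$ around the centre of a hexagon nearest
to the centre of the tile. Call the tile good if every arc of diameter at least
$S$ in the smaller disc, whose loop leaves the larger one, has at least
$\eta\,a(S)$ edges. Congruent tiles are independent.

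By {\bf (P3)}, the moduli of continuity of finitely many rescaled exploration
paths are tight. Together with Lemma \ref{lem:cover}, this gives $\eta>0$ and
$S_0$ such that a tile is bad with probability at most $\vep_0$ whenever
$S\ge S_0$.

By Lemma \ref{lem:tiles}, outside an event of probability
$CK^2v^{-2}e^{-c/v}$, every arc in $\La_{Kr}(z)$ of diameter at least $r/3$
meets at least $c/v$ congruent good tiles. For small $v$ it leaves the larger
disc of each of these tiles. It thus has at least $\eta\,a(S)$ edges in each of
the smaller discs, which are disjoint. By (\ref{eq:potter}), its length is at
least $c\eta\,v^{-1}a(vr)\ge c'v^{4/5}a(r)$. This exceeds $v\,a(r)$ for small
$v$. \halmos

\section*{References}
\small
\begin{list}{}{\leftmargin1.5em\itemindent-1.5em\itemsep0pt}
\item Camia, F., Newman, C.M.: Two-dimensional critical percolation: the full
scaling limit. Comm. Math. Phys. 268 (2006).
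\item De Marco, S.: Smoothness and asymptotic estimates of densities for SDEs
with locally smooth coefficients and applications to square root-type
diffusions. Ann. Appl. Probab. 21 (2011).
\item Dobrushin, R.L., Tirozzi, B.: The central limit theorem and the problem of
equivalence of ensembles. Comm. Math. Phys. 54 (1977).
\item Du, H., Gao, Y., Li, X., Zhuang, Z.: Sharp asymptotics for arm
probabilities in critical planar percolation. Comm. Math. Phys. 405 (2024).
\item Fournier, N., Printems, J.: Absolute continuity for some one-dimensional
processes. Bernoulli 16 (2010).
\item Garban, C., Pete, G., Schramm, O.: Pivotal, cluster, and interface
measures for critical planar percolation. J. Amer. Math. Soc. 26 (2013).
\item Holden, N., Li, X., Sun, X.: Natural parametrization of percolation
interface and pivotal points. Ann. Inst. H. Poincar\'e Probab. Statist. 58
(2022).
\item Lawler, G.F., Rezaei, M.A.: Minkowski content and natural
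parameterization for the Schramm--Loewner evolution. Ann. Probab. 43 (2015).
\item Nguyen, B.G.: Typical cluster size for two-dimensional percolation
processes. J. Statist. Phys. 50 (1988).
\item Nolin, P.: Near-critical percolation in two dimensions. Electron. J.
Probab. 13 (2008).
\item Penrose, M.D., Peres, Y.: Local central limit theorems in stochastic
geometry. Electron. J. Probab. 16 (2011).
\item Saleur, H., Duplantier, B.: Exact determination of the percolation hull
exponent in two dimensions. Phys. Rev. Lett. 58 (1987).
\item Sapoval, B., Rosso, M., Gouyet, J.-F.: The fractal nature of a diffusion
front and the relation to percolation. J. Physique Lett. 46 (1985).
\item Smirnov, S.: Critical percolation in the plane: conformal invariance,
Cardy's formula, scaling limits. C. R. Acad. Sci. Paris S\'er. I 333 (2001).
\item Smirnov, S., Werner, W.: Critical exponents for two-dimensional
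percolation. Math. Res. Lett. 8 (2001).
\item Weinrib, A., Trugman, S.A.: A new kinetic walk and percolation perimeters.
Phys. Rev. B 31 (1985).
\item Ziff, R.M.: Test of scaling exponents for percolation-cluster perimeters.
Phys. Rev. Lett. 56 (1986).
\end{list}

\end{document}
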